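\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\hypersetup{linkcolor=black,citecolor=blue}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}
\title[On resolution of Frobenius difference varieties]{On resolution of Frobenius difference varieties in large characteristic}
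\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study varieties in characteristic $p$ that are defined by polynomials of bounded degree in $x,x^q,\ldots,x^{q^m}$, where $q$ is an arbitrary power of $p$. We prove that, in every dimension, they admit projective log resolutions as soon as $p$ exceeds a bound which does not depend on $q$. This applies to purely inseparable covers and Artin-Schreier covers, whose degrees are not bounded. As an application, we resolve the quotient of $\BA^n$ by any $p$-subgroup of $\GL_n(\BF_p)$ when $p$ is large in terms of $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Resolution of singularities is known in characteristic zero \cite{Hi} and in dimension at most three \cite{CP}. In characteristic $p>0$ and higher dimension it is an open problem, although one has de Jong's alterations \cite{dJ}. Hironaka's theorem spreads out: a subvariety of $\BP^n$ has a resolution once $p$ is large in terms of $n$ and of the degrees of its equations. An explicit bound is given in \cite{BGMW}. However, this argument needs $p$ to exceed all the multiplicities that occur. It says nothing about equations such as
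\[
z^q=f(x)\qquad\text{or}\qquad z^q-g(x)z=f(x),
\]
with $q$ a power of $p$. These are the equations for which the methods of characteristic zero break down (see for example \cite{HP}).

In this paper, we allow the equations to involve the Frobenius. Let $k$ be an algebraically closed field of characteristic $p$ and let $q>1$ be a power of $p$. We say that an ideal sheaf on $\BP^n_k$ has \emph{$q$-complexity at most $(m,d)$} if it is generated by forms
\[
f(x,x^q,\ldots,x^{q^m}),\qquad x^{q}=(x_0^q,\ldots,x_n^q),
\]
where each $f$ is homogeneous in each of its $m+1$ groups of variables and has total degree at most $d$. We use the same words for the corresponding closed subscheme, and for the restriction of the ideal to a subvariety. Examples are the hypersurfaces above with $f$ and $g$ of bounded degree, towers of bounded length of such covers, and pullbacks of Lang torsors along maps of bounded degree.

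The paper is arranged as follows. Section \ref{prelim} collects the results that we use. In Section \ref{modulo} we prove a form of relative principalization in which the modification of the base is under control. In Section \ref{towers} we show that a certain sequence of such modifications comes to an end, and in Section \ref{corr} we apply this to a correspondence. These three sections take place in characteristic zero. We pass to characteristic $p$ in Section \ref{frob}, and we treat quotient singularities in Section \ref{quot}.

Resolutions in all dimensions and characteristics are known for some classes of varieties with much symmetry. Among them are toric and binomial varieties \cite{BM}, varieties with a torus action of small complexity \cite{MN}, and linear quotients by $\mathbb Z/p$ or $\alpha_p$ (see \cite{FL} and \cite{PRY}). The recent note of Perry and Schreieder \cite{PS} approaches large characteristic through tamely ramified covers. Approaches to the general problem have also been proposed in preprints such as \cite{Ti}; to our knowledge none has been verified, and we do not use them. Our main theorem needs neither symmetry nor tameness.

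\begin{Theorem}\label{main}
For all $n,m,d\geq 1$ there is an integer $p_0(n,m,d)$ with the following property. Let $k$ be an algebraically closed field of characteristic $p>p_0(n,m,d)$ and let $q>1$ be any power of $p$. Let $Z\subset \BP^n_k$ be an irreducible component, with its reduced structure, of a subscheme of $q$-complexity at most $(m,d)$. Let $\fa\subset\CO_Z$ be a nonzero ideal of $q$-complexity at most $(m,d)$.

Then there are a smooth projective variety $X$ and a birational morphism $X\to Z$ such that $\fa\CO_X$ is the ideal of a divisor with simple normal crossings support.
\end{Theorem}

Affine varieties are covered by taking closures. Note that we give no formula for $p_0$, and we do not claim that $X\to Z$ is an isomorphism over the smooth locus. From Theorem \ref{main} we obtain resolutions of wild quotient singularities.

\begin{Theorem}\label{quotthm}
For all $n,d\geq 1$ there is an integer $p_1(n,d)$ with the following property. Let $p>p_1(n,d)$, let $q>1$ be a power of $p$, and let $G\subset\GL_n$ be an algebraic subgroup over $\BF_q$ which is cut out by polynomials of degree at most $d$ in the matrix entries. Then $\BA^n_k/G(\BF_q)$ admits a projective birational morphism from a smooth variety.
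\end{Theorem}

\begin{Corollary}\label{pgroups}
If $p$ is large in terms of $n$, the same holds for $\BA^n_k/\Gamma$, for every $p$-subgroup $\Gamma\subset\GL_n(\BF_p)$.
\end{Corollary}

Let us explain the proof of Theorem \ref{main}. The variety $Z$ is a component of the locus $\{b=F\circ a\}$ in a correspondence
\[
Y\xleftarrow{\ a\ }C\xrightarrow{\ b\ }Y^{(q)}
\]
which comes from characteristic zero. Here $F$ is the $q$-Frobenius. Since $dF=0$, this locus is log smooth if $a$ is a log morphism and $b$ is log smooth. This principle underlies the theory of shtukas, and Lafforgue used it in a toroidal form \cite{La}. The difficulty is to arrange both conditions on the same model of $Y$. To make $b$ log smooth one blows up $Y$, and then $a$ is no longer defined. To define $a$ one blows up an ideal $I$ on $C$, and then $b$ is no longer log smooth.

We get out of this circle as follows. Along $Z$, a function pulled back by $b$ vanishes $q$ times as fast as the same function pulled back by $a$. Thus, at the scale of $I$, the point $b(c)$ cannot be distinguished from a point of the exceptional divisor. We show that the principalization of $I$ needs to know the base only at that scale (Proposition \ref{param}). Each round then depends on fewer parameters than the previous one, and after $\dim Y+1$ rounds none is left (Theorem \ref{termination}).

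The main input is the relative principalization of Abramovich, Temkin and W{\l}odarczyk \cite{ATW2}. The passage to a difference field of characteristic zero, and the use of valuations on which Frobenius acts by an infinite factor, are due to Hrushovski \cite{Hr}. We also borrow the dilated logarithmic diagonal from Abbes and Saito \cite{AS}, the presentation of a blow-up as a torus quotient from W{\l}odarczyk \cite{Wl}, and the use of coarsened valuations from the theory of local uniformization (see \cite{NS}).

\smallskip

{\bf Notation:} We denote by $K$ an algebraically closed field of characteristic zero. Schemes and stacks are of finite type over the ground field unless they are spectra of given rings. Log structures are fine and saturated, and $\times^{\log}$ is the fiber product in that category. Its underlying stack is finite over the ordinary fiber product. We put $\Theta=[\BA^1/\Gm]$, with the log structure of the origin, so a map to $\Theta$ is a line bundle with a section. For log stacks we refer to \cite{Ol}.

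\section{Preliminaries}\label{prelim}

\subsection{Pairs}
A \emph{pair} is a smooth $K$-scheme $B$ with a simple normal crossings divisor $\partial B$, which gives it a log structure. Its \emph{strata} are the connected components of the intersections of components of $\partial B$. A \emph{monomial} at a point is a unit times a product of integer powers of local equations of these components. An ideal is \emph{monomial} if it is locally generated by monomials. A \emph{toroidal modification} is a composite of blow-ups of strata, with the preimage of $\partial B$ as boundary. It is log \'etale, and it maps every stratum onto a stratum.

A stack $X$ which is log smooth over a field is normal, and its log structure is that of a divisor $\partial X$ \cite{Ka}. A morphism from $X$ to a pair $B$ is a log morphism exactly when the preimage of $\partial B$ lies in $\partial X$. An invertible ideal on $X$ is called monomial if its zero locus lies in $\partial X$.

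Let $T$ be a torus. A \emph{$T$-pair} is an irreducible quasi-projective pair $B$ with an action of $T$ that preserves $\partial B$. We write $[B]=[B/T]$. Toroidal modifications of $T$-pairs are equivariant.

\begin{Lemma}\label{basic}
Let $J$ be a nonzero $T$-stable ideal on a $T$-pair $B$.
\begin{enumerate}
\item If $J$ is stable under logarithmic derivations, then it is monomial. A monomial ideal becomes invertible on some toroidal modification.
\item There is a toroidal modification $B_1\to B$ with $J\CO_{B_1}=\CM J'$, where $\CM$ is invertible and monomial and $V(J')$ contains no stratum. The set $V(J')$ lies over the locus where $J$ is not monomial.
\item There is a blow-up $B'\to B$ of a $T$-stable ideal with zero set $V(J)$ such that $J\CO_{B'}$ is invertible and $B'$, with the preimage of $\partial B\cup V(J)$, is a $T$-pair.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) is standard, see \cite{ATW1} and \cite[Chapter 3]{Ko}, and (3) is functorial principalization \cite[Chapter 3]{Ko}. For (2), let $\CM(J)$ be the smallest ideal that contains $J$ and is stable under logarithmic derivations. Its formation commutes with log \'etale pullback. By (1) we can choose $B_1$ such that $\CM=\CM(J)\CO_{B_1}$ is invertible. Then $J'=\CM^{-1}J\CO_{B_1}$ satisfies $\CM(J')=\CO_{B_1}$. The ideal of a stratum is stable under logarithmic derivations, so it cannot contain $J'$. Finally, $\CM(J)=J$ wherever $J$ is monomial.
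\end{proof}

\subsection{Resolution of morphisms}
We use two theorems in characteristic zero. The first is weak toroidalization \cite[Theorem 1.1]{ADK}.

\begin{Theorem}\label{ADK}
Let $C\to Y$ be a dominant morphism of projective $K$-varieties and let $D\subsetneq C$ be closed. There are pairs $C_0$, $B_0$ with projective birational morphisms to $C$, $Y$ such that the induced map $C_0\to B_0$ is a log smooth morphism and $\partial C_0$ contains the preimage of $D$.\qed
\end{Theorem}

The second is the principalization theorem of \cite[\S 1.2]{ATW2}. It uses \emph{Kummer blow-ups}, whose centers are locally generated by relative coordinates and roots of monomials. We only need to know that they are proper birational morphisms of Deligne-Mumford type, that the center becomes a relatively ample invertible ideal, and that they commute with strict smooth morphisms.

\begin{Theorem}\label{ATW}
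Consider log smooth morphisms of schemes $X\to B$, with $B$ log smooth over $K$, together with a generically nonzero ideal $I\subset\CO_X$. There is a procedure $\mathcal P$ which either fails, or gives a sequence of Kummer blow-ups $X'\to X$ with centers over $V(I)$ such that $X'\to B$ is log smooth and $I\CO_{X'}$ is invertible and monomial. It has the following properties.
\begin{enumerate}
\item There is a projective birational log morphism $B_0\to B$, with $B_0$ log smooth over $K$, such that $\mathcal P$ succeeds for $X\times^{\log}_BB_0\to B_0$.
\item If $\mathcal P$ succeeds, then it succeeds after a dominant logarithmic base change, and after pullback along a strict smooth morphism $\tilde X\to X$. In both cases the new sequence is the pullback of the old one, with the empty blow-ups omitted.\qed
\end{enumerate}
\end{Theorem}

\subsection{Tame stacks}
Call a morphism of stacks \emph{tame projective} if it is proper, its relative inertia is finite with linearly reductive fibers, and there is a line bundle on the source a power of which descends to an ample bundle on the coarse space of each geometric fiber. This class is stable under composition and base change (see \cite{AOV} for tame stacks). It contains projective morphisms, Kummer blow-ups, and root stacks of any order.

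\begin{Proposition}\label{destack}
Let $Z$ be a projective variety over an algebraically closed field $k$ and let $\fa\subset\CO_Z$ be an ideal. Suppose that $E\to Z$ is birational and tame projective, that $E$ is log smooth over $k$, and that $\fa\CO_E$ is invertible and monomial. Then the conclusion of Theorem \ref{main} holds for $(Z,\fa)$.
\end{Proposition}

\begin{proof}
The resolution of log regular schemes by log blow-ups is functorial for strict smooth morphisms \cite[\S 3.4]{IT}, so it applies to $E$. After blowing up the strata as well, we may assume that $E$ is a smooth tame stack and that $\partial E$ has simple normal crossings. By destackification (\cite{Be}, \cite{BR}), there is a sequence $E'\to E$ of blow-ups with smooth centers and root stacks along divisors, such that the coarse space $X$ of $E'$ is smooth and the preimage of $\partial E$ maps into a simple normal crossings divisor of $X$. The morphism $X\to Z$ is projective and birational. The map $E'\to\Bl_\fa Z$ factors through $X$, so $\fa\CO_X$ is invertible.
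\end{proof}

\section{Principalization Modulo a Parameter}\label{modulo}

In all of Section \ref{modulo}, $B$ is a $T$-pair. We put $B^+=B\times\BA^1$ and $T^+=T\times\Gm$. We denote by $s$ the coordinate of $\BA^1$ and we add $\{s=0\}$ to the boundary, so that $[B^+]=[B]\times\Theta$. The base change in Theorem \ref{ATW} need not be equivariant. Our goal is to show that, for an ideal containing $s$, a base change of the following kind is enough.

\begin{Definition}\label{adm}
An \emph{admissible modification} of $B^+$ is a composite of morphisms of $T^+$-pairs $B'\to B_1\to B^+$, where $B_1\to B^+$ is a toroidal modification, $B'\to B_1$ is the blow-up of a $T^+$-stable ideal $\fb$ that contains a power of $s$, and $\partial B'$ is the preimage of $\partial B_1$.
\end{Definition}

\begin{Proposition}\label{param}
Let $X\to[B]$ be a log smooth morphism of stacks and let $I\subset\CO_X$ be an ideal. There are an admissible modification $B'$ of $B^+$ and a sequence of Kummer blow-ups
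\[
X'\longrightarrow (X\times\Theta)\times^{\log}_{[B^+]}[B'],
\]
with centers over $\{s=0\}$, such that $X'\to[B']$ is log smooth and $(I,s)\CO_{X'}$ is invertible and monomial.
\end{Proposition}

The ideal $(I,s)$ does not change if we move a point by a multiple of $s$, or by an element of $T^+$. We will use a general motion of this kind to avoid the center of the base change of Theorem \ref{ATW}.

\subsection{The dilated diagonal}\label{dilated}
Let $V$ be a log smooth $K$-scheme with a chart $P\to M_V$. Consider the scheme of triples $(x,x',\lambda)$ in $V\times V\times\operatorname{Hom}(P^{\rm gp},\Gm)$ with $u(x')=\lambda(u)u(x)$ for all $u\in P$. It is strict and smooth over both factors $V$, and the diagonal is a section with normal bundle $T^{\log}V$. Multiply it by $\BA^1$, blow up the diagonal in the fiber $s=0$, and let $R(V)$ be the open subset where $s$ generates the exceptional ideal. Then:
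\begin{enumerate}
\item[(a)] the two projections $p_1,p_2:R(V)\to V^+=V\times\BA^1$ are strict and smooth, and they have a common section $\varepsilon$;
\item[(b)] they agree over $s=0$, where $R(V)$ is the vector bundle $T^{\log}V$;
\item[(c)] if $z_1,z_2,\ldots$ are local equations of the diagonal that form relative coordinates, then the $\xi_i=z_i/s$ are coordinates along $\varepsilon$, and
\begin{equation}\label{taylor}
p_2^*f=\sum_\alpha p_1^*\big(s^{|\alpha|}\partial_\alpha f\big)\,\xi^\alpha\qquad (f\in\CO_{V^+}).
\end{equation}
\end{enumerate}
Here the $\partial_\alpha$ with $|\alpha|\leq i$ form a basis of the sheaf $\CD^{\leq i}$ of logarithmic differential operators of order at most $i$ on $V$.

Suppose that $V\to B$ is log smooth and that we have compatible charts. For $i=1,2$ we get a strict morphism
\begin{equation}\label{corresp}
R(V)\longrightarrow V^+\times_{B^+,\,p_i}R(B)
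\end{equation}
of smooth $V^+$-schemes. Over $s=0$ it is the surjection from $T^{\log}V$ onto the pullback of $T^{\log}B$. Hence it is smooth near $s=0$ and its image contains the locus $s=0$. By (b), for every ideal $I$ on $V$ the two pullbacks of $(I,s)$ to $R(V)$ are equal.

\subsection{Proof of Proposition \ref{param}}
Choose a scheme $V$ with a strict smooth surjection to $X\times_{[B]}B$. Apply Theorem \ref{ATW}(1) to $V^+\to B^+$ and $(I,s)$, and write the resulting modification as $B_0=\Bl_{J_0}B^+$. After multiplying $J_0$ by an invertible ideal, we may assume that $\partial B_0$ lies over $V(J_0)$. Then $\mathcal P$ succeeds after base change along any dominant log morphism from a pair to $B^+$ on which $J_0$ becomes invertible and monomial, since such a morphism factors through $B_0$.

\smallskip
\noindent{\bf Step 1.} Let $J_1$ be the smallest $T^+$-stable ideal containing $J_0$, and set
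\[
J=\sum_{i\geq 0}s^i\,\CD^{\leq i}(J_1),
\]
with the operators of $B$. This ideal is $T^+$-stable. Where $s\neq0$, it is stable under the logarithmic derivations of $B$ and under $s\partial_s$, so it is monomial there. By Lemma \ref{basic}(2) and (3), there is an admissible modification $B'$ on which $J$ becomes invertible and monomial.

\smallskip
\noindent{\bf Step 2.} Cover $B$ by finitely many open subsets that have charts, and let $R$ be the disjoint union of their dilated diagonals. By \eqref{taylor} and faithful flatness of completion, $p_2^*J_1\subset p_1^*J$ near the section $\varepsilon$. Let $O_1\subset B'\times_{B^+,p_1}R$ be the open subset where these two ideals become equal.

The smooth morphism $O_1\to B'$ is surjective. Indeed, let $x\in B'$ and let $\mu$ generate $J\CO_{B',x}$. For some local section $f$ of $J_1$ and some $\alpha$, the function $s^{|\alpha|}\partial_\alpha f/\mu$ is a unit at $x$. By \eqref{taylor}, $p_2^*f/\mu$ does not vanish identically on the fiber over $x$ near $\varepsilon(x)$. This fiber is smooth, so the function is a unit at some point of it.

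Now define $h:O_1\times T^+\to B^+$ by $h(x,t)=t\cdot p_2(x)$. On a $T^+$-stable affine open subset, write $f\in J_0$ as a sum of homogeneous components $f_\chi$. These components generate $J_1$, and
\[
h^*f=\sum_\chi\chi(t)\,p_2^*f_\chi.
\]
The characters of $T^+$ are linearly independent and $p_2^*J_1$ is invertible on $O_1$. Therefore the open subset $O\subset O_1\times T^+$ where $h^*J_0=p_2^*J_1$ maps onto $O_1$. We have obtained a strict smooth surjection $O\to[B']$, and a log morphism $h:O\to B^+$ such that $\mathcal P$ succeeds for $V^+\times^{\log}_{B^+,h}O\to O$.

\smallskip
\noindent{\bf Step 3.} For $i=1,2$ let $X_i\to O$ be the logarithmic pullback of $X\times\Theta$ along $p_i:O\to[B^+]$. The maps $h$ and $p_2$ are isomorphic as maps to $[B^+]$. Hence $V^+\times^{\log}_{B^+,h}O$ is a strict smooth cover of $X_2$. Apply \eqref{corresp} \'etale locally on $V$ and pull back to $O$. This gives a scheme which is strict and smooth over both $X_1$ and $X_2$, covers their loci $s=0$, and on which the two pullbacks of $(I,s)$ agree. Let $\tilde X$ be a scheme that \'etale covers its fiber product over $X_2$ with $V^+\times^{\log}_{B^+,h}O$. By Theorem \ref{ATW}(2), $\mathcal P$ succeeds for $\tilde X\to O$.

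Put $X''=(X\times\Theta)\times^{\log}_{[B^+]}[B']$, so that $X_1=X''\times_{[B']}O$. The morphism $\tilde X\to X''$ is strict and smooth, and its image contains $\{s=0\}$. Through either projection, the morphism
\[
\tilde X\times_{X''}\tilde X\longrightarrow O\times_{[B']}O
\]
arises from $\tilde X\to O$ by a base change followed by a strict smooth pullback. Both projections are surjective, so no blow-up becomes empty. By Theorem \ref{ATW}(2), the two pullbacks of our sequence of centers coincide. The sequence therefore descends to the image of $\tilde X$ in $X''$. Its centers lie over $s=0$, so it extends to $X''$. The required properties of $X'$ can be checked on a smooth cover.\qed

\section{Towers of Models}\label{towers}

In all of Section \ref{towers}, $Y$ is a projective $K$-variety with function field $L$. Our goal is Theorem \ref{termination}.

\subsection{Triples}\label{triples}
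A \emph{model of level $r$} is a $\Gm^r$-pair with an equivariant projective birational morphism to $Y\times\BA^r$, whose boundary contains the locus $s_1\cdots s_r=0$. Its function field is $L_r=L(s_1,\ldots,s_r)$, and $L$ is the field of rational functions of degree zero.

A \emph{chart} $(U;x_1,\ldots,x_l)$ of a model $B$ is a stable affine open subset $U$, together with nonzero homogeneous generators $x_i$ of $K[U]$ which include equations $u_1,u_2,\ldots$ of the components of $\partial B\cap U$. By Sumihiro's theorem, every model is covered by finitely many charts.

A \emph{triple} $(B,W,S)$ of level $r$ consists of two models $B$, $W$ of level $r$ and a stable closed subset $S\subsetneq W$, such that the birational map $W\dashrightarrow B$ is a log morphism on $W\setminus S$.

\begin{Lemma}\label{prepare}
For every triple $(B,W,S)$ there is a model $\tilde W=\Bl_JW$, where $J$ is a stable ideal with zero set $S$, such that:
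\begin{enumerate}
\item $\partial\tilde W$ is the preimage of $\partial W\cup S$, and the ideal of $S$ becomes an invertible ideal $(e)$ on $\tilde W$;
\item $\tilde W\to B$ is a log morphism;
\item $B$ is covered by charts $(U;x_1,\ldots,x_l)$ such that, at every point of $\tilde W$ over $U$, each $x_i$ either divides $e$ or is divisible by $e$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply Lemma \ref{basic}(3) to the ideal of $S$ and to the base ideal of $W\dashrightarrow B$. This gives (1) and (2). Choose a finite cover of $B$ by charts, and let $\mathfrak c_i$ be the ideal of the scheme-theoretic closure in $B$ of $\{x_i=0\}\subset U$. Apply Lemma \ref{basic}(3) again to make all the ideals $(\mathfrak c_i,e)$ invertible. This gives (3). All the centers lie over $S$, so the composite is the blow-up of a stable ideal whose zero set lies in $S$. Multiply that ideal by the ideal of $S$ to get $J$.
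\end{proof}

Fix such a $\tilde W$, and let $B'=\Bl_\fb B_1\to B_1\to B^+$ be any admissible modification. By Lemma \ref{basic}(1) and (2), there is a toroidal modification $W'\to\tilde W\times\BA^1$ which maps to $B_1$ and on which
\begin{equation}\label{factor}
\fb\,\CO_{W'}=\CM\,\fb',
\end{equation}
where $\CM$ is invertible and monomial and $S'=V(\fb')$ contains no stratum. Note that $S'\subset\{s=0\}$. Away from $S'$ the map to $B_1$ lifts to a log morphism to $B'$. Thus $(B',W',S')$ is a triple of level $r+1$, with $s_{r+1}=s$. We call it a \emph{successor} of $(B,W,S)$.

A \emph{tower} is a sequence of triples $(B_r,W_r,S_r)$ of levels $r=0,1,2,\ldots$, each a successor of the one before. We write $\tilde W_r=\Bl_{J_r}W_r$ for the models of Lemma \ref{prepare} that are used along the way.

\subsection{Valuations}
We consider valuations $w$ of $L_r$, of any rank, which are trivial on $K$ and satisfy $w(s_i)\geq0$ for all $i$. They have a center on every model of level at most $r$. We use the same letter for a valuation and its restrictions. For a closed subset $S$ of a model, $w(S)$ is the value of its ideal.

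Let $x$ be the center of $w$ on a model $B$. Adjoin to $\CO_{B,x}$ all the monomials of nonnegative value and localize at the center of $w$. We denote the resulting ring by $\CO_{B,w}$. By Lemma \ref{basic}(1) it is the union of the local rings at the centers of $w$ on the toroidal modifications of $B$. In particular, it does not change under toroidal modifications. Define
\[
\delta_B(w)=\text{transcendence degree over $K$ of the residue field of }\CO_{B,w}\cap L .
\]

Take a chart $(U;x_1,\ldots,x_l)$ that contains $x$. Then $\CO_{B,w}$ is a localization of the graded ring
\[
A_w=K[U]\big[\,u^\beta : w(u^\beta)\geq0\,\big],
\]
where $u^\beta$ runs over the Laurent monomials in the $u_i$. Let $H_w$ be the multiplicative group generated by those $x_i$ and $u^\beta$ that have value zero, and let $H_w^0$ be its subgroup of elements of degree zero. It is finitely generated.

\begin{Lemma}\label{residue}
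The residue field of $\CO_{B,w}\cap L$ is generated over $K$ by the residues of the elements of $H^0_w$.
\end{Lemma}

\begin{proof}
Let $h\in\CO_{B,w}\cap L$. The ideal $\{g\in A_w: gh\in A_w\}$ is homogeneous and contains an element of value zero, hence a homogeneous one. So $h=f/g$ with $f,g\in A_w$ homogeneous of the same degree and $w(g)=0$. Write $f$ and $g$ as $K$-linear combinations of products $x^\alpha u^\beta$ of that degree, with $\alpha\geq 0$ and $w(u^\beta)\geq0$. The products of value zero lie in $H_w$, and at least one of them occurs in $g$. Divide $f$ and $g$ by it and take residues.
\end{proof}

Given a tower, consider the following condition on a valuation $w$ of $L_r$:
\begin{equation}
w(S_i)\geq N\,w(s_{i+1})\quad\text{for all } 0\leq i<r \text{ and all integers } N\geq1. \tag{$*_r$}
\end{equation}
It passes to coarsenings of $w$. It depends only on the values of $w$ on the components of $\partial W_r$, because $s_{i+1}$ and the ideal of $S_i$ generate invertible monomial ideals on $W_r$ for $i<r$.

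\begin{Theorem}\label{termination}
In any tower, if $w$ satisfies $(*_r)$ and $w(S_r)>0$, then
\[
\delta_{B_r}(w)\leq\dim Y-r .
\]
In particular, for $r=\dim Y+1$, no valuation that satisfies $(*_r)$ has its center in $S_r$.
\end{Theorem}

\subsection{Proof of Theorem \ref{termination}}
The case $r=0$ is clear. Assume the statement for $r$ and put $c=\dim Y-r$. Write $(B,W,S)$ and $(B',W',S')$ for the triples of levels $r$ and $r+1$, and use the notation of Subsection \ref{triples}. Let $w$ satisfy $(*_{r+1})$ and $w(S')>0$. We suppose that $\delta_{B'}(w)\geq c$ and derive a contradiction.

We have $w(s)>0$. Let $\Delta$ be the convex subgroup of the value group generated by $w(s)$. Call a function \emph{small} if its value lies in $\Delta$, and \emph{large} if its value is greater than every element of $\Delta$. By $(*_{r+1})$, $e$ is large. Put
\[
\CO=\CO_{W',w}=\CO_{\tilde W\times\BA^1,w}.
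\]
This ring contains $\CO_{B^+,w}$. Let $\mathfrak m$ be its maximal ideal and let $\fq$ be the ideal generated by the large monomials. Then
\begin{equation}\label{absorb}
\fq\subset\mu\,\mathfrak m\quad\text{for every small monomial }\mu .
\end{equation}
Choose a chart $(U;x_1,\ldots,x_l)$ as in Lemma \ref{prepare}(3) that contains the center of $w$. A divisor of $e$ is a monomial. Hence \emph{every small $x_i$ is a monomial on $\tilde W$, and every other $x_i$ lies in $\fq$.}

Let $w_1$ be the coarsening of $w$ modulo $\Delta$. The group $H$ generated by $H_{w_1}$ and $s$ consists of small monomials on $\tilde W\times\BA^1$. Its part of degree zero is $H^0=H^0_{w_1}$. Let $A\subset L$ be the $K$-algebra generated by $H^0$, and let $\fr\subset A$ be the prime ideal of large elements.

\smallskip
\noindent{\bf Claim 1:} {\sl We have $\dim A/\fr=c$, and $w(f)=0$ for all $f\in A\setminus\fr$.}
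\smallskip

{\sl Proof of the claim:} Let $\kappa$ be the fraction field of $A/\fr$, and let $\bar w$ be the valuation that $w$ induces on $\kappa$. The valuation $w_1$ satisfies $(*_r)$ and $w_1(S)>0$. By Lemma \ref{residue} and the induction hypothesis, $\kappa$ has transcendence degree $\delta_B(w_1)\leq c$.

Since $w_1(s)=0$ and $B'\to B^+$ is toroidal where $s\neq0$, we have
\[
\CO_{B',w}\subset\CO_{B',w_1}=\CO_{B^+,w_1}.
\]
By Lemma \ref{residue} for the chart $U\times\BA^1$, the residue field of $\CO_{B^+,w_1}\cap L$ is again $\kappa$. It follows that the residue field of $\CO_{B',w}\cap L$ embeds in the residue field of $\bar w$. The latter therefore has transcendence degree at least $c$. This forces $\kappa$ to have transcendence degree $c$ and $\bar w$ to be trivial, which proves the claim.

\smallskip
In particular, the elements of $H^0$ are monomials of value zero, so $A\subset\CO$.

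\smallskip
\noindent{\bf Claim 2:} {\sl We have $\fr\subset\fq$. Hence every element of $A$ is a unit of $\CO$ or lies in $\fq$.}
\smallskip

{\sl Proof of the claim:} Choose a toroidal modification $W''\to W'$ such that $H^0$ consists of units at the center $y$ of $w$. Let $t_1,\ldots,t_j$ be the large ones among the local equations of the components of $\partial W''$ at $y$, and let $z$ be the generic point of the stratum that they cut out. Let $w_2$ be the monomial valuation with center $z$ and with $w_2(t_i)=w_1(t_i)$. It agrees with $w_1$ on all monomials at $y$. Thus it satisfies $(*_r)$ and $w_2(S)>0$, and $H^0\subset H^0_{w_2}$. By the induction hypothesis, the prime ideal
\[
\fr_2=A\cap(t_1,\ldots,t_j)\CO_{W'',y}
\]
satisfies $\dim A/\fr_2\leq\delta_B(w_2)\leq c$. But $\fr_2\subset\fr$ and $\dim A/\fr=c$. As $A$ is finitely generated, $\fr=\fr_2\subset\fq$. The last assertion follows from Claim 1.

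\smallskip
{\sl End of the proof.} Form the ring $A_w$ for the chart $U\times\BA^1$ of $B^+$. The equivariant rational map from $\Spec A_w$ to $B_1$ is defined at the center of $w$. So it is defined after inverting a homogeneous element of value zero. Since $\fb$ is stable, $\fb\CO$ is generated by homogeneous elements $f\in A_w$.

Write such an $f$ as a linear combination of products $x^\alpha\cdot u^\beta s^\gamma$ of one degree, with $\alpha\geq0$ and $w(u^\beta s^\gamma)\geq0$. A large product lies in $\fq$: either it has a large factor $x_i$, or it is a large monomial. A small product lies in $H$. Therefore either $f\in\fq$, or
\[
f\equiv\mu f_0 \pmod{\fq}\qquad\text{with }\mu\in H\cap\CO,\quad f_0\in A .
\]
By Claim 2 and \eqref{absorb}, $f$ lies in $\fq$ or is a monomial times a unit of $\CO$. The ideal $\fb$ contains a power of $s$, so $\fb\CO\supset\fq$ by \eqref{absorb}. Thus $\fb\CO$ is generated by monomials. These are totally ordered by divisibility, so by \eqref{factor} the ideal $\fb'\CO$ is generated by a single monomial. This monomial is not a unit, since $w(S')>0$. Hence, on some toroidal modification of $W'$, the ideal $\fb'$ vanishes along a boundary component. That component maps onto a stratum of $W'$, which then lies in $S'$. This contradicts the choice of $W'$.\qed

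\section{Correspondences}\label{corr}

Let $\sigma$ be an automorphism of $K$, and write $Y^\sigma$ for the base change of $Y$ along $\sigma$. In this section $Y$ is a projective $K$-variety, $C\subset Y\times Y^\sigma$ is a closed subvariety that dominates both factors, and $\fa\subset\CO_C$ is a nonzero ideal. A model $B$ of level $r$ comes with a representable projective morphism $[B]\to Y\times\Theta^r$. So a map to $[B]$ has $r$ coordinates with values in $\Theta$.

\begin{Proposition}\label{stacks}
There are a tower $(B_r,W_r,S_r)$, a sequence of log stacks $\cdots\to C_1\to C_0$ over $C$, and compatible log morphisms
\[
[W_r]\xleftarrow{\ a_r\ }C_r\xrightarrow{\ b_r\ }[B_r]^\sigma
\]
that lift the two projections of $C$, such that:
\begin{enumerate}
\item each $b_r$ is log smooth;
\item $C_0\to C$ is projective and birational, and $\fa\CO_{C_0}$ is invertible and monomial;
\item with $I_r=a_r^{-1}J_r\cdot\CO_{C_r}$, there is a birational and tame projective morphism
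\[
C_{r+1}\longrightarrow\Bl_{I_r}(C_r)\times\Theta
\]
over $C_r$. The last coordinate of $a_{r+1}$ is the projection to $\Theta$, and the last coordinate of $b_{r+1}$ is given by the exceptional divisor.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $W_0\to Y$ be a projective resolution, with empty boundary. Blow up $C$ so that it maps to $W_0$ and $\fa$ becomes invertible. Then apply Theorem \ref{ADK} to the map to $Y^\sigma$ and to the zero set of $\fa$. This gives $b_0:C_0\to B_0^\sigma$. Let $S_0\subsetneq W_0$ be a closed subset outside which $W_0\dashrightarrow B_0$ is defined and avoids $\partial B_0$.

Suppose that level $r$ has been constructed. Apply Proposition \ref{param} to $b_r$ and $I_r$. After twisting by $\sigma^{-1}$, we obtain an admissible modification $B_{r+1}$ of $B_r^+$. We also obtain a stack $C'$ which is log smooth over $[B_{r+1}]^\sigma$, is birational and tame projective over $C_r\times\Theta$, and on which $(I_r,s)$ is invertible and monomial. Let $(B_{r+1},W_{r+1},S_{r+1})$ be a successor of $(B_r,W_r,S_r)$.

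The stack $C'$ maps to the blow-up of $C_r\times\Theta$ along $(I_r,s)$. In that blow-up, the open substack where $I_r$ and $s$ generate the same ideal is
\[
\big[\big(\Spec_{C_r}\CO[s,I_r/s]\setminus V(I_r/s)\big)/\Gm\big]=\Bl_{I_r}(C_r),
\]
and $s$ defines the exceptional divisor on it. Let $C''\subset C'$ be its preimage. It is birational and tame projective over $\Bl_{I_r}(C_r)$. On $C''$ the ideal $I_r$ is invertible and monomial, so $a_r$ lifts to a log morphism $C''\to[\tilde W_r]$. Define
\[
C_{r+1}=(C''\times\Theta)\times^{\log}_{[\tilde W_r]\times\Theta}[W_{r+1}].
\]
Let $a_{r+1}$ be the second projection and let $b_{r+1}$ be the composite $C_{r+1}\to C''\to[B_{r+1}]^\sigma$. Since $W_{r+1}$ is a toroidal modification of $\tilde W_r\times\BA^1$, the map $C_{r+1}\to C''\times\Theta$ is log \'etale, projective and birational. The stack $\Theta$ is log smooth over $K$. Hence $b_{r+1}$ is log smooth and (3) holds.
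\end{proof}

\section{Frobenius Equalizers}\label{frob}

The goal of this section is to prove Theorem \ref{main}. We start with the transversality statement from the introduction.

\begin{Lemma}\label{transversal}
Let $k$ be a perfect field of characteristic $p$, let $q>1$ be a power of $p$, and let $F:\mathcal B\to\mathcal B^{(q)}$ be the relative $q$-Frobenius of a log stack $\mathcal B$ over $k$. Let $a:X\to\mathcal B$ be a log morphism and let $b:X\to\mathcal B^{(q)}$ be log smooth. Then the equalizer
\[
E=X\times^{\log}_{(b,\,Fa),\ \mathcal B^{(q)}\times\mathcal B^{(q)}}\mathcal B^{(q)}
\]
is log smooth over $k$.
\end{Lemma}

\begin{proof}
Let $D\subset D'$ be a strict closed immersion of affine log schemes over $k$, with an ideal $N$ of square zero. A $D$-point of $E$ is a map $x:D\to X$ with an isomorphism $bx\simeq Fax$. The $q$-th power map kills $N$ and $1+N$, so the absolute Frobenius of the log scheme $D'$ factors through $D$. Hence $Fax$ has a canonical extension $y:D'\to\mathcal B^{(q)}$, and $Fax'\simeq y$ for every extension $x'$ of $x$. Since $b$ is log smooth, there is an extension $x'$ with an isomorphism $bx'\simeq y$ that extends the given one. This is the required $D'$-point of $E$.
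\end{proof}

\subsection{Passage to characteristic zero}
Suppose that Theorem \ref{main} fails for some $n,m,d$. Then there are counterexamples $(k_i,q_i,Z_i,\fa_i)$ whose characteristics tend to infinity. We may assume that the number and the multidegrees of the polynomials that occur do not depend on $i$. Fix a nonprincipal ultrafilter; ``almost all $i$'' refers to it. Let $K\subset\Omega$ be the ultraproducts of the fields $k_i\subset k_i(Z_i)$. Then $K$ is algebraically closed of characteristic zero. The $q_i$-th power maps give an endomorphism $\sigma$ of $\Omega$ which restricts to an automorphism of $K$.

The generic points of the $Z_i$ give a point $\xi\in\BP^n(\Omega)$. Put $\eta=(\xi,\sigma\xi,\ldots,\sigma^{m-1}\xi)$. Let $Y\subset(\BP^n_K)^m$ be the closure of $\eta$. Then $Y^\sigma$ is the closure of $\sigma\eta$, and the closure $C\subset Y\times Y^\sigma$ of $(\eta,\sigma\eta)$ dominates both factors. We may regard $C$ as a subvariety of $(\BP^n_K)^{m+1}$. The ultraproducts of the polynomials that define the given subschemes vanish on $C$. Those that define the $\fa_i$ generate a nonzero ideal $\fa\subset\CO_C$.

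Apply Proposition \ref{stacks} and stop at level $r=\dim Y+1$. Let $U\subset C_r$ be the complement of $a_r^{-1}(S_r)$. By the definition of a triple, $a_r$ induces a log morphism $a:U\to[B_r]$. We also have the log smooth morphism $b=b_r:U\to[B_r]^\sigma$.

All our modifications are birational. So there is a dense open subset $C^\circ\subset C$ with the following property. The locus in $C_r$ over $C^\circ$ where all the $\Theta$-coordinates are invertible maps isomorphically to $C^\circ$, lies in $U$, and has trivial log structure; and $a$, $b$ map it into open subsets of $[B_r]$, $[B_r]^\sigma$ that have trivial log structure and are identified with open subsets of $Y$, $Y^\sigma$. We shrink $C^\circ$ so that the analogous locus in each $C_j$, $j<r$, is also $C^\circ$ and does not meet $V(I_j)$.

These finitely many data are defined over a finitely generated subring of $K$, and so they specialize to $k_i$ for almost all $i$. For almost all $i$ the specializations keep all the properties listed in Proposition \ref{stacks} and above. In particular, tame projective morphisms remain so, because their stabilizers have bounded order. The twist by $\sigma$ becomes the Frobenius twist by $q_i$. From now on we work with these specializations, and we drop the index $i$ when possible.

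Put $Q=\{y\in Y:(y,Fy)\in C\}$, a closed subscheme of $C$. For almost all $i$, the map $x\mapsto(x,x^q,\ldots,x^{q^{m-1}})$ embeds $Z$ in $Q$, the generic point of $Z$ lies in $C^\circ$, and $\fa$ restricts to the given ideal on $Z$. Moreover, the projection to the first factor $\BP^n$ embeds $Q$ in the given subscheme of which $Z$ is a component. Hence \emph{$Z$ is an irreducible component of $Q$.}

\subsection{A tame modification of $Z$}
For $0\leq j\leq r$, the $\Theta$-coordinates of $a_j$ and $b_j$ give a map $C_j\to C\times\Theta^j\times\Theta^j$. Let $E_j$ be its ordinary fiber product with
\[
Q\times\Theta^j\longrightarrow C\times\Theta^j\times\Theta^j,\qquad (y,t)\longmapsto\big((y,Fy),\,t,\,t^q\big).
\]
By Proposition \ref{stacks}(3), $E_{j+1}$ is obtained from $E_j$ in three steps. We pull back the blow-up of $I_j$, take the $q$-th root stack of the pulled back exceptional divisor, and then pull back $C_{j+1}\to\Bl_{I_j}(C_j)\times\Theta$. Therefore $E_r\to Q$ is tame projective, and it is an isomorphism over $Q\cap C^\circ$. Let $Z'\subset E_r$ be the reduced closure of the generic point of $Z$. Then $Z'\to Z$ is birational and tame projective.

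\begin{Lemma}\label{avoid}
For almost all $i$, the image of $Z'$ in $C_r$ lies in $U$.
\end{Lemma}

\begin{proof}
Suppose not. Then for almost all $i$ there are a valuation ring $V_i$, with valuation $v_i$, and a map $\Spec V_i\to Z'$ which sends the generic point to the generic point and the closed point into $a_r^{-1}(S_r)$. The composite map to $[W_r]$ lifts to $W_r$, since $\Gm^r$-torsors over $V_i$ are trivial. By the definition of $E_r$ and Proposition \ref{stacks}(3), this $V_i$-point of $W_r$ satisfies
\begin{equation}\label{scale}
v_i(J_j)=q_i\,v_i(s_{j+1})\qquad(0\leq j<r).
\end{equation}
The ultraproduct of these points is a point of the $K$-variety $W_r$ with values in a valuation ring. Its generic point is $(\eta,t_1,\ldots,t_r)$ with all $t_j\neq0$, and its closed point lies in $S_r$. Adjoin indeterminates $\tau_1,\ldots,\tau_r$ with the Gauss valuation, and translate the point by $(\tau_1,\ldots,\tau_r)\in\Gm^r$. This does not change the values of stable ideals. The new point dominates $W_r$, so it defines a valuation $w$ of $L_r$ with $w(S_r)>0$.

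Since $q_i\to\infty$, equation \eqref{scale} gives $w(J_j)\geq Nw(s_{j+1})$ for all $N$. The ideal $J_j$ contains a power of the ideal of $S_j$, so $w$ satisfies $(*_r)$. This contradicts Theorem \ref{termination}.
\end{proof}

\noindent{\sl Proof of Theorem \ref{main}.}
Take an index $i$ for which all of the above holds. Let $E$ be the logarithmic equalizer of $b$ and $Fa$ on $U$, and let $E^{\rm ord}$ be the ordinary one. By Lemma \ref{transversal}, $E$ is log smooth over $k$, and it is finite over $E^{\rm ord}$.

The equalizer of the two composite maps $U\to Y^{(q)}\times\Theta^r$ is $E_r\times_{C_r}U$. Since $[B_r]\to Y\times\Theta^r$ is representable and separated, $E^{\rm ord}$ is a closed substack of $E_r\times_{C_r}U$. By Lemma \ref{avoid}, $Z'$ is a closed substack of it as well. Over $C^\circ$, the stacks $E$, $E^{\rm ord}$ and $E_r$ all coincide with $Q\cap C^\circ$. As $Z$ is a component of $Q$, it follows that $Z'$ is a component of $E^{\rm ord}$.

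The stack $E$ is normal. Hence its connected component $E^\circ$ through the generic point of $Z$ is finite and birational over $Z'$. Thus $E^\circ\to Z$ is birational and tame projective. The map $E^\circ\to C_0$ is a log morphism, so $\fa\CO_{E^\circ}$ is invertible and monomial. By Proposition \ref{destack}, $(Z_i,\fa_i)$ is not a counterexample. This contradiction proves the theorem.\qed

\section{Quotient Singularities}\label{quot}

In this section we deduce Theorem \ref{quotthm} and Corollary \ref{pgroups}. The point is to find equations of bounded $q$-complexity for a model of the quotient.

\smallskip
\noindent{\sl Proof of Theorem \ref{quotthm}.}
Put $\Gamma=G(\BF_q)$. For $v\in\BA^n$ let $M(v)$ be the matrix with columns $v,Fv,\ldots,F^{n-1}v$, and let $V^\circ\subset\BA^n$ be the open subset where it is invertible. By Dickson's theorem \cite{Di}, the ring of invariants of $\GL_n(\BF_q)$ is the polynomial ring in the coefficients $c=(c_0,\ldots,c_{n-1})$ of the relation $F^nv=\sum_j c_jF^jv$. Moreover, $V^\circ$ is a $\GL_n(\BF_q)$-torsor over $\{c_0\neq0\}$. We have
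\[
F(M(v))=M(v)A(c),
\]
where $A(c)$ is the companion matrix of $c$.

Let $P$ be the space of polynomials of degree at most $d$ in the entries of an $n\times n$ matrix $x$. The group $\GL_n$ acts on it by $(g\phi)(x)=\phi(xg)$. Let $P_0\subset P$ be the subspace of polynomials that vanish on $G$, and let $l$ be its dimension. It gives an $\BF_q$-point $y_0\in\BP(\wedge^lP)$ whose stabilizer in $\GL_n(\BF_q)$ is $\Gamma$. Consider the closed subscheme
\[
N=\big\{(c,y)\in\BA^n\times\BP(\wedge^lP)\ :\ y\wedge A(c)F(y)=0\big\}.
\]
After pullback to $V^\circ$, the substitution $y=M(v)^{-1}y'$ turns its equations into $F(y')=y'$. So, over $\{c_0\neq0\}$, the scheme $N$ is the finite \'etale cover attached to the $\GL_n(\BF_q)$-set $\BP(\wedge^lP)(\BF_q)$. The orbit of $y_0$ gives a component isomorphic to $V^\circ/\Gamma$.

Let $Z$ be the closure of this component in $\BP^n\times\BP(\wedge^lP)$. Under the Segre embedding, $Z$ is a component of a subscheme of $q$-complexity at most $(1,d')$ in $\BP^{n'}$, where $n'$ and $d'$ are bounded in terms of $n$ and $d$. For large $p$, Theorem \ref{main} gives a projective resolution $X\to Z$. The preimage $X^\circ\subset X$ of $\BA^n\subset\BP^n$ is smooth, and it is projective over $\BA^n=\Spec k[c]$. Hence it maps to the normalization of $\Spec k[c]$ in the function field of $V^\circ/\Gamma$. This normalization is $\BA^n/\Gamma$, and $X^\circ\to\BA^n/\Gamma$ is projective and birational.\qed

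\smallskip
\noindent{\sl Proof of Corollary \ref{pgroups}.}
Assume $p>n$. After conjugation, $\Gamma$ consists of upper unitriangular matrices. By the Lazard correspondence \cite{Lz}, $\log\Gamma$ is a Lie subalgebra $\mathfrak g$ of the strictly upper triangular matrices over $\BF_p$. Then $G=\exp(\mathfrak g\otimes k)$ is an algebraic subgroup defined over $\BF_p$, with $G(\BF_p)=\Gamma$. Inside the unitriangular group it is cut out by linear forms in $\log g$, and these have degree at most $n$. Now apply Theorem \ref{quotthm} with $q=p$ and $d=n$.\qed

\end{document}
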